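\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde O}
\newcommand{\ecc}{\mathrm{ecc}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\vol}{\mathrm{vol}}

\title{Dominating Sets, Representatives, and\\
Approximating Undirected Diameter Below $7/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known trade-off between time and accuracy for the diameter of a sparse
undirected graph is due to Cairo, Grossi and Rizzi [SODA 2016]. It gives ratio $3/2$
in $\Ot(m\sqrt n)$ time and ratio $7/4$ in $\Ot(mn^{1/3})$ time, up to an additive
error of one edge weight. No ratio below $7/4$ was known in time polynomially less
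than $m^{3/2}$.

We give a combinatorial Las Vegas algorithm with ratio $12/7$ and running time
$\Ot(mn^{2/5})$, again with an additive error of less than one edge weight. More
generally, for every $k\ge 2$ we obtain ratio $2-1/(2^k-\frac12)$ in
$\Ot(mn^{1/(k+1/2)})$ time. Earlier algorithms needed ratio $2-1/2^k$ to get
polynomially below $m^{1+1/k}$, so none of these thresholds is optimal. For
unweighted graphs we also give a $12/7$-approximation with no additive error in
$O(m^{1.458})$ time.

Our starting point is the construction of diameter spanners by Choudhary and Gold,
which connects any two vertices through two members of small dominating sets. We show
how to move the members of a dominating set slightly so that all their pairwise
distances can be checked by searches with little overlap. Finally, we prove that the
dominating sets of Cairo, Grossi and Rizzi are optimal, so our bounds cannot be
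obtained by shrinking those sets.
\end{abstract}

\section{Introduction}

This paper studies how quickly the diameter of an undirected graph can be approximated
within a factor less than two. Let $G$ have $n$ vertices, $m$ edges, maximum edge
weight $W$ and diameter $D$.\footnote{Graphs are undirected and connected unless stated
otherwise. Edge weights are integers in $[1,W]$, and $W=1$ is the unweighted case. The
notation $\Ot(\cdot)$ suppresses factors polylogarithmic in $n$ and $W$, and $k$ is
always a constant.} A shortest-path search from every vertex finds $D$ in $\Ot(mn)$
time, and a single search gives a $2$-approximation. We call $\widehat D$ an
\emph{almost $c$-approximation} if $\widehat D\le D\le c\widehat D+W$.

Building on Aingworth et al.~\cite{ACIM99}, Roditty and Vassilevska
Williams~\cite{RV13} computed an almost $3/2$-approximation in $\Ot(m\sqrt n)$ time.
Cairo, Grossi and Rizzi~\cite{CGR16} extended this to a sequence of algorithms: for
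each $k\ge1$, an almost $(2-2^{-k})$-approximation takes $\Ot(mn^{1/(k+1)})$ time. In
sparse graphs these bounds have stood for ten years. Kirkpatrick, Roditty, Qi and
Vassilevska Williams~\cite{KRQV26} recently matched them deterministically.

The known reductions point to a different trade-off. A series of
papers~\cite{RV13,BRSVW18,Li21,Bonnet21,DLV21} showed that a ratio below $2-1/(k+1)$
requires $m^{1+1/k-o(1)}$ time, unless $(k+1)$-Orthogonal Vectors can be solved
polynomially faster than by exhaustive search. The best ratio achievable in time
polynomially below $m^{3/2}$ was thus only known to lie, conditionally, between $5/3$
and $7/4$. The gap between the two trade-offs is a well-known open problem;
see~\cite{ADLV23,KRQV26}. Its first case is the following.

\begin{question}\label{q:one}
Is there an $\epsilon>0$ such that the diameter of a sparse undirected graph has an
almost $(7/4-\epsilon)$-approximation in $O(m^{3/2-\epsilon})$ time?
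\end{question}

The same question arises at each later step of the trade-off.

\begin{question}\label{q:two}
For $k\ge 2$, is $2-2^{-k}$ the best ratio that can be achieved in time polynomially
below $m^{1+1/k}$?
\end{question}

We show that the answer to Question~\ref{q:one} is yes, and that the answer to
Question~\ref{q:two} is no for every $k\ge2$.

\subsection{Our Contributions}

All our algorithms are Las Vegas. They output two vertices whose distance is the
estimate $\widehat D$.

\subsubsection{A $12/7$-Approximation}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a combinatorial algorithm that computes, for any weighted undirected graph, an
estimate satisfying
\[
\widehat D\;\le\; D\;\le\;\lceil 12\widehat D/7\rceil+W-1 .
\]
Its expected running time is $\Ot(mn^{1/3}+m^{4/5}n^{3/5})$, which is at most
$\Ot(mn^{2/5})$.
\end{theorem}

For $m=\Ot(n)$ this is $\Ot(n^{7/5})$ time. The previous bound for any ratio below
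$7/4$ was $\Ot(n^{3/2})$.

\paragraph{Technique.}
We build on the $5/3$-diameter spanner of Choudhary and Gold~\cite{CG18}. It uses
\emph{dominating-set-pairs}: either a small random sample is fairly close to all
vertices, or the neighbourhood of the vertex farthest from the sample is very close to
all vertices. In the second case the spanner keeps only the shortest paths between
dominating vertices, and connects $s$ to $t$ through a dominator of $s$ and a dominator
of $t$. Such paths certify an upper bound on the diameter. However, finding them with
one search per dominator is too slow for us.

Suppose that we must either find a distance larger than $7$ or prove that $D\le12$, in
units for which the edges are very short. For a parameter $T$, the hard case gives a set
$X$ of $n/T$ vertices within distance $2$ of every vertex. Partition the graph into cells
around $X$. If a search shows that a vertex has eccentricity at most $7$, then all
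vertices within distance $5$ of it can be discarded as endpoints of a distance larger
than $12$.

We add two steps. First, with $\Ot(T)$ searches we discard enough vertices that each
remaining cell has a \emph{representative}, and the balls of radius $5$ around the
representatives overlap little. Second, we move each cell centre by at most $1/2$
towards its representative, to a vertex that we call an \emph{anchor}. The ball of
radius $7/2$ around the anchor lies in the ball of radius $5$ around the
representative. Hence we can cheaply check whether all pairs of anchors are within
distance $7$. If they are, then any two remaining vertices are within distance
$\frac52+7+\frac52=12$.

\subsubsection{Additional Approximations}

The method improves every threshold in Question~\ref{q:two}.

\begin{theorem}\label{thm:general}
Let $k\ge2$ and $c_k=2-\frac{2}{2^{k+1}-1}$. There is a combinatorial algorithm that
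computes, for any weighted undirected graph, an estimate satisfying
$\widehat D\le D\le\lceil c_k\widehat D\rceil+W-1$. Its expected running time is
\[
\Ot\Big(mn^{\frac1{k+1}}+m\,(n^3/m)^{\frac1{2k+1}}\Big),
\]
which is at most $\Ot(mn^{2/(2k+1)})$.
\end{theorem}

The table lists the first resulting bounds for sparse graphs, with the new ones in bold.
\[
\begin{array}{l|ccccccc}
\text{ratio}&3/2&\mathbf{12/7}&7/4&\mathbf{28/15}&15/8&\mathbf{60/31}&31/16\\\hline
\text{exponent of }n&3/2&\mathbf{7/5}&4/3&\mathbf{9/7}&5/4&\mathbf{11/9}&6/5
\end{array}
\]
When $m\ge n^{1+1/(k+1)}$, Theorem~\ref{thm:general} has the same running time as the
$(2-2^{-k})$-approximation of~\cite{CGR16} and a strictly smaller ratio. In sparser
graphs it is slower than that algorithm, and the gain in the ratio shrinks as $k$ grows.
We do not determine the optimal trade-off. In particular, ratio $5/3$ in
$O(m^{3/2-\epsilon})$ time remains open.

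In unweighted graphs, fast matrix multiplication lets us remove the rounding. Let
$\omega\le3$ be any constant such that $b\times b$ Boolean matrices can be multiplied in
$\Ot(b^\omega)$ time.

\begin{theorem}\label{thm:pure}
For any unweighted undirected graph, an estimate satisfying
$\widehat D\le D\le 12\widehat D/7$ can be computed in
$\Ot\big(m^{1+\frac{\omega+1}{\omega+5}}\big)$ expected time.
\end{theorem}

The exponent is less than $1.458$ by~\cite{ADVXXZ25}. It is less than $1.449$ with the
recently announced bound of $9/4$ on the matrix multiplication exponent~\cite{OpenAI26}.

\subsubsection{Optimality of the Known Dominating Sets}

The algorithm of~\cite{CGR16} searches from a set of $\Ot(n^{1/(k+1)})$ vertices that is
within distance about $(1-2^{-k})D$ of every vertex. One might try to answer
Question~\ref{q:two} by finding a small set with a smaller domination radius. This is
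impossible.

\begin{theorem}\label{thm:lower}
Fix $k\ge2$ and a positive multiple $R$ of $2^k$. There are arbitrarily large unweighted
graphs with $m=O(n)$ and $(1-2^{-k})R\le D\le R$ in which every set that is at distance
less than $(1-2^{-k})R$ from all vertices has size $\Omega(n^{1/k})$.
\end{theorem}

\subsection{More Related Work}

Chechik et al.~\cite{CLRSTV14} removed the additive error from the $3/2$-approximation,
in $\Ot(\min\{m^{3/2},mn^{2/3}\})$ time. Other bounds are available for denser
unweighted graphs. Backurs et al.~\cite{BRSVW18} obtain ratio $3/2$ in $\Ot(n^2)$ time,
and Kirkpatrick et al.~\cite{KRQV26} obtain ratio $5/3$ in $\Ot(nm^{3/5})$ time, both
with a constant additive error. If a larger additive error is acceptable, one can also
first pass to a near-additive spanner~\cite{EP04}. None of these beats $n^{3/2}$ with a
ratio below $7/4$ when the graph is already sparse.

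Two later works also use distances between pairs of dominating vertices.
Li~\cite{Li21} used them in \emph{nondeterministic} algorithms, which may guess the
connecting paths. The closest algorithm to ours is that of Abboud, Dalirrooyfard, Li and
Vassilevska Williams~\cite{ADLV23}. It achieves ratio $7/4$ in directed unweighted graphs
in $O(m^{1.458})$ time, by using sparse matrix multiplication to test whether small balls
around dominating vertices intersect. We take the ball-intersection test from their work.
Anchors are what lower the ratio, and the choice of representatives is what avoids matrix
multiplication and lowers the exponent.

Our choice of representatives repeatedly samples from a set of candidates and then
shrinks that set, as does the near-linear time eccentricity algorithm of~\cite{CG18}.
Here there is one candidate set per cell, and all of them are shrunk together. We
estimate weights of balls by sampling, in the manner of Cohen~\cite{Cohen97}. Thorup and
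Zwick~\cite{TZ01} used repeated sampling to obtain a different family of balls with small
overlap; their construction is applied to the diameter in~\cite{BRSVW18,KRQV26}.

The lower bounds cited above were originally stated under the Strong Exponential Time
Hypothesis. Refutations of the Exponential Time Hypothesis were announced in 2026
(see~\cite{Fischer26} for an account), which is why we quoted them as reductions from
Orthogonal Vectors. Our results use no hypothesis.

\section{Preliminaries}

Let $G=(V,E)$ have $n\ge2$ vertices. We use the following notation.
\begin{itemize}
\itemsep0em
\item $d(u,v)$: the distance between $u$ and $v$; also $d(v,S)=\min_{u\in S}d(v,u)$,
which is $\infty$ if $S=\emptyset$.
\item $\ecc(v)$: the largest distance from $v$ to a vertex.
\item $B(v,h)$: the set of vertices at distance at most $h$ from $v$.
\item $\vol(S)$: the sum of the degrees of the vertices in $S$.
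\item $\eta$: the value $W-1$, which is $0$ in unweighted graphs.
\item $z^+$: the value $\max\{z,0\}$.
\end{itemize}
A search from a vertex or from a set takes $\Ot(m)$ time. A truncated search computes
$B(v,h)$, with the distances from $v$, in $\Ot(\vol(B(v,h)))$ time. All radii below are
integers.

\begin{definition}[Dominating set, cells]
A set $X\subseteq V$ is \emph{$r$-dominating} if $d(v,X)\le r$ for all $v\in V$. Given
such a set, fix a shortest-path forest rooted at $X$. The \emph{cell} $V_x$ of $x\in X$
is the vertex set of the tree rooted at $x$.
\end{definition}

The cells partition $V$, and every vertex of $V_x$ is within distance $r$ of $x$.

\begin{definition}[Test]
An \emph{$(R,\rho)$-test} either returns two vertices at distance more than $R$, or
correctly declares that $D\le R+\rho$.
\end{definition}

During a test, to \emph{probe} a vertex $v$ means to compute $\ecc(v)$ and, if it exceeds
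$R$, to end the test by returning $v$ and a vertex farthest from it. So as long as the
test is running, the set $P$ of probed vertices satisfies
\begin{equation}\label{eq:probe}
d(s,P)\le\rho\quad\Longrightarrow\quad \ecc(s)\le R+\rho .
\end{equation}

We need three standard lemmas, which we prove in the form that we use.

\begin{lemma}\label{lem:search}
Let $F$ be a nondecreasing integer function with $F(R)\ge R$. Using $O(\log(nW))$ calls
to $(R,F(R)-R)$-tests with $R\ge1$, we can find two vertices whose distance $\widehat D$
satisfies $\widehat D\le D\le F(\widehat D)$.
\end{lemma}
\begin{proof}
Maintain integers $\ell<h$ such that $D\le F(h)$, and two vertices at distance more than
$\ell$. Start with $\ell=0$, $h=nW$ and any two distinct vertices. While $h>\ell+1$, a
test with $R=\lfloor(\ell+h)/2\rfloor$ lets us replace one of $\ell,h$ by $R$. At the end
the stored pair has distance $\widehat D\ge h$.
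\end{proof}

\begin{lemma}\label{lem:split}
Let $d(u,v)\le\ell$, and let $a\ge0$ be an integer. On a shortest path from $u$ to $v$,
let $z$ be the last vertex with $d(u,z)\le a$. Then $d(z,v)\le(\ell-a+\eta)^+$.
\end{lemma}
\begin{proof}
If $z\ne v$, then the next vertex is at distance at least $a+1$ from $u$. Hence
$d(u,z)\ge a+1-W=a-\eta$.
\end{proof}

For $X=V$, the next lemma is the dominating-set-pair construction of~\cite{CG18}, which
has its origin in~\cite{RV13,CGR16}. For general $X$ it is one level of the hierarchy
of~\cite{CGR16}.

\begin{lemma}\label{lem:pair}
Let $\rho=R-g+\eta$ for an integer $g\ge0$, and let $T\ge1$. Suppose that we are given an
$r$-dominating set $X$ with $r\le\rho$. In $\Ot(mT)$ expected time we can either complete
an $(R,\rho)$-test or find a $(2r+g)$-dominating set $X'$ with $|X'|\le|X|/T$.
\end{lemma}
\begin{proof}
Form a set $S$ by $\lceil8T\ln n\rceil$ independent uniform draws from $X$, and let $w$
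be a vertex farthest from $S$. If $d(w,S)\le\rho$, probe all of $S$. By \eqref{eq:probe}
this completes the test.

Otherwise, probe $w$ and put $X'=X\cap B(w,\rho)$. If $|X'|>|X|/T$, start again. This
requires $S$ to miss a ball of radius $\rho$ that contains more than a $1/T$ fraction of
$X$, which has probability at most $n\cdot n^{-8}$.

To see that $X'$ dominates, take $v\in V$. As $d(w,v)\le R$, Lemma~\ref{lem:split} gives a
vertex $z$ with $d(w,z)\le\rho-r$ and $d(z,v)\le(R-\rho+r+\eta)^+=g+r$. Some $x\in X$ has
$d(x,z)\le r$. Then $x\in X'$ and $d(x,v)\le2r+g$.
\end{proof}

\section{A $12/7$-Approximation of Diameter}\label{sec:main}

Lemma~\ref{lem:pair} leaves us with a dominating set $X$ of size up to $n/T$. When $T$ is
much smaller than $\sqrt n$, we cannot afford to probe all of $X$. There are two
difficulties in using truncated searches instead. We need many balls with little overlap,
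and their centres must be close to all vertices of their cells. The next two subsections
address these in turn.

\subsection{Representatives with Small Overlap}

We keep a set $U$ of candidates, namely the vertices not yet excluded by
\eqref{eq:probe}. Each cell spreads one unit of weight evenly over its candidates. If
some ball of radius $\rho$ is heavy, then probing its centre makes substantial progress
summed over all cells. If no ball is heavy, then the balls around one random candidate
per cell overlap little. Algorithm~\ref{alg:rep} implements this. We write
$U_x=U\cap V_x$, and call $x$ \emph{live} if $U_x\ne\emptyset$.

\begin{algorithm}[!ht]
$P\gets\emptyset$;\quad $U\gets V$;\quad $K\gets\max\{1,|X|/T\}$;\quad
$h\gets\lceil400\ln n\rceil$\;
\While{true}{
  \For{$i=1$ \KwTo $h$}{
    form $S_i$: each live $x$, independently with probability $1/K$, contributes a
    uniformly random vertex of $U_x$\;
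    compute $d(v,S_i)$ for all $v\in V$\;
  }
  \eIf{some $v\in V$ has $d(v,S_i)\le\rho$ for at least $h/2$ indices $i$}{
    add one such $v$ to $P$, and set $U\gets U\setminus B(v,\rho)$\;
  }{
    leave the loop\;
  }
}
\lForEach{live $x$}{choose $s_x\in U_x$ uniformly and independently}
\caption{Choosing Representatives}\label{alg:rep}
\end{algorithm}

\begin{lemma}\label{lem:rep}
Let $(V_x)_{x\in X}$ be a partition of $V$, and let $\rho\ge0$ and $T\ge1$. Put
$K=\max\{1,|X|/T\}$ and $Q=6K+4\log_2n$. In $\Ot(mT+mK)$ expected time we can compute a
set $P$ of $O(T\log n)$ vertices, a set $Y\subseteq X$, and a vertex $s_x\in V_x$ for
each $x\in Y$, such that:
\begin{enumerate}
\itemsep0em
\item[(i)] every vertex $v$ with $d(v,P)>\rho$ lies in $V_x$ for some $x\in Y$;
\item[(ii)] every vertex lies in at most $Q$ of the balls $B(s_x,\rho)$, $x\in Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
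Run Algorithm~\ref{alg:rep}, and let $Y$ consist of the $x$ that are live at the end. At
all times $U=\{v: d(v,P)>\rho\}$, so (i) holds.

At the start of an iteration, define
\[
f_x(v)=\frac{|U_x\cap B(v,\rho)|}{|U_x|}\quad\text{for live }x,
\qquad \load(v)=\sum_{x\text{ live}}f_x(v).
\]
The probability that $d(v,S_i)\le\rho$ is $p(v)=1-\prod_x(1-f_x(v)/K)$. Therefore
\begin{equation}\label{eq:load}
1-e^{-\load(v)/K}\;\le\; p(v)\;\le\;\load(v)/K .
\end{equation}
By Hoeffding's inequality, the fraction of indices $i$ with $d(v,S_i)\le\rho$ is within
$1/10$ of $p(v)$, except with probability $2e^{-h/50}\le2n^{-8}$. Each iteration but the
last removes a vertex from $U$, so there are at most $n+1$ iterations. Thus all these
estimates are accurate, except with probability $2(n+1)n^{-7}$. Assume that they are. By
\eqref{eq:load}, a vertex has load at least $2K/5$ when it is added to $P$. When the loop
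ends, every vertex has $p(v)\le3/5$, and so has load at most $K\ln(5/2)<K$.

To bound $|P|$, consider the potential
\[
\Phi=\sum_{x\text{ live}}\big(1+\ln|U_x|\big),\qquad 0\le\Phi\le|X|(1+\ln n).
\]
Removing a fraction $f<1$ of $U_x$ lowers the term of $x$ by $\ln\frac1{1-f}\ge f$.
Removing all of $U_x$ lowers it by at least $1$. So adding $v$ to $P$ lowers $\Phi$ by at
least $\load(v)\ge2K/5$. It follows that $|P|\le\frac52T(1+\ln n)$.

Since distances are symmetric, $v\in B(s_x,\rho)$ holds with probability $f_x(v)$. The
number of balls containing $v$ is thus a sum of independent indicators with mean
$\load(v)\le K\le Q/6$. By the Chernoff bound, it exceeds $Q$ with probability at most
$2^{-Q}\le n^{-4}$. A union bound gives (ii), except with probability $n^{-3}$.

Both guarantees can be verified. We restart as soon as $|P|$ exceeds
$\frac52T(1+\ln n)$. After the loop we compute the balls $B(s_x,\rho)$ one by one, and
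restart as soon as a vertex has appeared in more than $Q$ of them. Each iteration of the
loop costs $\Ot(m)$. The truncated searches scan each edge $O(Q)$ times in total. An
attempt therefore costs $\Ot(mT+mK)$, and it fails with probability at most
$2(n+1)n^{-7}+n^{-3}<1/2$.
\end{proof}

\subsection{Anchors}

A representative $s_x$ may be at distance $2r$ from another vertex of its cell. The centre
$x$ is within distance $r$ of the whole cell, but only a smaller ball around it is sure to
lie in $B(s_x,\rho)$. We use vertices between $s_x$ and $x$. There are two per cell, which
serves only to avoid a loss from rounding.

Let $X$ be $r$-dominating, let $Y\subseteq X$, and let $s_x\in V_x$ for $x\in Y$. Let $R$
and $\tau$ be integers such that
\[
\sigma:=2\tau-R-\eta\qquad\text{satisfies}\qquad0\le\sigma\le\tau .
\]
Put $\alpha=\lfloor\sigma/2\rfloor$ and $\beta=\lceil\sigma/2\rceil$. On the forest path
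from $s_x$ to $x$, let $a_x$ be the last vertex within distance $\alpha$ of $s_x$, and let
$b_x$ be the last vertex within distance $\beta$ of $s_x$. These are the \emph{anchors} of
$x$. All anchors can be read off the forest in $O(n)$ time. Define
\[
L_x=B(a_x,\tau-\alpha),\qquad M_x=B(b_x,\tau-\beta).
\]

\begin{lemma}\label{lem:anchor}
The following hold for all $x,y\in Y$, not necessarily distinct.
\begin{enumerate}
\itemsep0em
\item[(i)] Both $L_x$ and $M_x$ are contained in $B(s_x,\tau)$.
\item[(ii)] $d(a_x,b_y)\le R$ if and only if some $v\in L_x\cap M_y$ has
$d(a_x,v)+d(v,b_y)\le R$.
\item[(iii)] If $d(a_x,b_y)\le R$, then all $s\in V_x$ and $t\in V_y$ satisfy
$d(s,t)\le R+\max\{2r,\;4r+2\eta-\sigma\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) and the ``if'' direction of (ii) follow from the triangle inequality. For the
other direction, suppose that $d(a_x,b_y)\le R$. By Lemma~\ref{lem:split}, a shortest path
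from $a_x$ to $b_y$ contains a vertex $v$ with $d(a_x,v)\le\tau-\alpha$ and
\[
d(v,b_y)\le(R-\tau+\alpha+\eta)^+=(\tau-\sigma+\alpha)^+=\tau-\beta .
\]
This vertex is as required.

For (iii), Lemma~\ref{lem:split} gives $d(x,a_x)\le(r+\eta-\alpha)^+$ and
$d(y,b_y)\le(r+\eta-\beta)^+$. The integers $r+\eta-\alpha$ and $r+\eta-\beta$ differ by
at most one, so both are nonnegative or both are nonpositive. Hence
$d(x,a_x)+d(y,b_y)\le(2r+2\eta-\sigma)^+$. Going from $s$ to $t$ through $x,a_x,b_y,y$
gives $d(s,t)\le R+2r+(2r+2\eta-\sigma)^+$.
\end{proof}

\subsection{The Algorithm}

We now combine representatives and anchors into a test.

\begin{lemma}\label{lem:test}
Let $R\ge1$ and $0\le g\le R/2$ be integers, and put $\rho=R-g+\eta$. Suppose that we are
given an $r$-dominating set $X$ with
\begin{equation}\label{eq:budget}
4r+3g\le2R .
\end{equation}
Then for any $T\ge1$ we can perform an $(R,\rho)$-test in $\Ot(mT+mK+nK^2)$ expected
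time, where $K=\max\{1,|X|/T\}$.
\end{lemma}

\begin{algorithm}[!ht]
compute the cells of $X$\;
compute $P$, $Y$ and $(s_x)_{x\in Y}$ by Lemma~\ref{lem:rep}\;
probe every vertex of $P$\;
\lForEach{$x\in Y$}{compute $a_x,b_x,L_x,M_x$ with $\tau=\rho$}
\ForEach{$x\in Y$}{
  \ForEach{$v\in L_x$ and $y\in Y$ with $v\in M_y$}{
    \lIf{$d(a_x,v)+d(v,b_y)\le R$}{mark $y$ for $x$}
  }
  \lIf{some $y\in Y$ is not marked for $x$}{\Return $(a_x,b_y)$}
}
\Return ``$D\le R+\rho$''\;
\caption{An $(R,\rho)$-Test from a Dominating Set}\label{alg:test}
\end{algorithm}

\begin{proof}
The test is Algorithm~\ref{alg:test}. With $\tau=\rho$ we have
$\sigma=R-2g+\eta=\rho-g$. So $0\le\sigma\le\tau$, and the anchors are defined.

By Lemma~\ref{lem:anchor}(ii), $y$ is marked for $x$ exactly when $d(a_x,b_y)\le R$. Any
returned pair is therefore at distance more than $R$. Suppose that the last line is
reached, and take $s,t\in V$. If either of them is within distance $\rho$ of $P$, then
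$d(s,t)\le R+\rho$ by \eqref{eq:probe}. Otherwise $s\in V_x$ and $t\in V_y$ for some
$x,y\in Y$, and Lemma~\ref{lem:anchor}(iii) applies. By \eqref{eq:budget},
\[
2r\le R-\tfrac32g\le\rho
\qquad\text{and}\qquad
4r+2\eta-\sigma=4r+2g-R+\eta\le R-g+\eta=\rho .
\]
So again $d(s,t)\le R+\rho$, and the declaration is correct.

We turn to the running time. The first three lines take $\Ot(mT+mK)$ expected time. By
Lemma~\ref{lem:rep}(ii) and Lemma~\ref{lem:anchor}(i), each vertex lies in at most
$Q=\Ot(K)$ of the sets $L_x$ and in at most $Q$ of the sets $M_y$. Computing all these
sets thus takes $\Ot(mQ)$ time. While doing so, we store at each vertex $v$ the list of
pairs $(y,d(v,b_y))$ with $v\in M_y$. The nested loops then examine at most $Q^2$ pairs
$(x,y)$ for each $v$, and $nQ^2$ in total.

The marks are kept in one array indexed by $Y$ and stamped with the current $x$. We also
count the distinct $y$ marked for $x$. The array needs to be scanned only if this count is
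less than $|Y|$, which happens at most once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $R\ge1$, put $g=\lfloor2R/7\rfloor$ and $\rho=R-g+\eta$. Then
$R+\rho=\lceil12R/7\rceil+W-1$. By Lemma~\ref{lem:search}, it suffices to perform an
$(R,\rho)$-test.

Apply Lemma~\ref{lem:pair} to the $0$-dominating set $V$. Unless the test is completed,
we obtain a $g$-dominating set of size at most $n/T$. With $r=g$, condition
\eqref{eq:budget} reads $7g\le2R$, so Lemma~\ref{lem:test} applies. As
$K\le\max\{1,n/T^2\}$, the expected time is
\[
\Ot\big(mT+mn/T^2+n^3/T^4\big).
\]
For $T=\max\{n^{1/3},(n^3/m)^{1/5}\}$ the first term dominates, which gives the stated
bound. Finally, $m\ge n-1$ implies $T=O(n^{2/5})$.
\end{proof}

\section{Additional Diameter Approximations}

We now vary the construction in two ways. The first uses a smaller dominating set. The
second extends every ball by one edge.

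\subsection{The General Trade-off}

Repeating Lemma~\ref{lem:pair} divides the size of the dominating set by $T$ each time,
and roughly doubles its radius. We stop one level earlier than~\cite{CGR16} and finish
with Lemma~\ref{lem:test}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Given $R\ge1$, put $g=\lfloor2R/(2^{k+1}-1)\rfloor$ and $\rho=R-g+\eta$. Then $g\le R/2$
and $R+\rho=\lceil c_kR\rceil+W-1$. Again it suffices to perform an $(R,\rho)$-test.

Let $r_j=(2^j-1)g$, so that $r_0=0$ and $r_{j+1}=2r_j+g$. We have
\begin{equation}\label{eq:general}
4r_{k-1}+3g=(2^{k+1}-1)g\le2R .
\end{equation}
In particular, $r_j\le R/2\le\rho$ for all $j\le k-1$. So we may apply
Lemma~\ref{lem:pair} $k-1$ times, starting from $V$. This either completes the test or
gives an $r_{k-1}$-dominating set of size at most $n/T^{k-1}$. By \eqref{eq:general},
Lemma~\ref{lem:test} applies to this set, with $K\le\max\{1,n/T^k\}$. The expected time
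is
\[
\Ot\big(mT+mn/T^k+n^3/T^{2k}\big).
\]
For $T=\max\{n^{1/(k+1)},(n^3/m)^{1/(2k+1)}\}$ the first term dominates. As $m\ge n-1$,
we have $T=O(n^{2/(2k+1)})$.
\end{proof}

\subsection{Unweighted Graphs with No Additive Error}

As in~\cite{CLRSTV14}, we bound the volume of balls instead of their size, so that we can
also afford their neighbours. The extended balls may overlap heavily. We therefore test
them for intersection by sparse matrix multiplication, as in~\cite{ADLV23}, using the
split into light and heavy columns of Yuster and Zwick~\cite{YZ05}.

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Here $\eta=0$. Given $R\ge1$, put
\[
\rho=\lfloor5R/7\rfloor,\qquad\tau=\rho+1,\qquad r=R-\tau,\qquad\sigma=2\tau-R .
\]
Since $5R/7<\tau\le R$, we have $r\ge0$ and $0\le\sigma\le\tau$. We claim that
\begin{equation}\label{eq:pure}
\max\{2r,\;4r-\sigma\}\le\rho .
\end{equation}
Indeed, $7\rho\ge5R-6$ gives $4r-\sigma=5R-6-6\rho\le\rho$. The inequality $2r\le\rho$ is
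equivalent to $2R-2\le3\rho$. For $R\ge4$ this follows from
$3\rho\ge(15R-18)/7\ge2R-2$. For $R\le3$ we have $r=0$.

As $R+\rho=\lfloor12R/7\rfloor$, it suffices by Lemma~\ref{lem:search} to perform an
$(R,\rho)$-test. Form a set $P$ by $\lceil8T\ln n\rceil$ independent draws from $V$, with
probabilities proportional to the degrees, and probe its vertices. Let
$U=\{u:d(u,P)>\rho\}$. With probability at least $1-n^{-7}$, every $u\in U$ satisfies
$\vol(B(u,\rho))\le2m/T$. We restart if a search below finds this bound violated. A
breadth-first search from $u$ to depth $\tau$ scans only edges incident to $B(u,\rho)$.
So for $u\in U$ it takes $O(b)$ time and finds at most $b$ vertices, where
$b=\lceil2m/T\rceil+1$.

If $U=\emptyset$, then \eqref{eq:probe} completes the test. Otherwise probe some
$w\in U$ and put $X=B(w,\tau)$. Then $|X|\le b$, and $X$ is $r$-dominating because
$\ecc(w)\le R$. Let $Y$ consist of the $x\in X$ whose cell meets $U$. For each $x\in Y$,
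choose any $s_x\in U\cap V_x$, and compute $B(s_x,\tau)$, the anchors, and the sets
$L_x$ and $M_x$. The searches for $L_x$ and $M_x$ can be confined to the edges incident
to $B(s_x,\rho)$. All this takes $\Ot(mT+b^2)$ expected time.

The radii of $L_x$ and $M_y$ add up to $2\tau-\sigma=R$. So by
Lemma~\ref{lem:anchor}(ii), these sets intersect exactly when $d(a_x,b_y)\le R$. If
$L_x\cap M_y=\emptyset$ for some $x,y\in Y$, we return $(a_x,b_y)$. Otherwise
\eqref{eq:probe}, Lemma~\ref{lem:anchor}(iii) and \eqref{eq:pure} show that
$D\le R+\rho$.

It remains to find all intersecting pairs. There are at most $2b$ sets, of total size at
most $2b^2$. Call a vertex \emph{light} if it lies in at most
$\Delta=b^{(\omega-1)/2}$ of them. Listing the pairs that share a light vertex takes
$O(b^2\Delta)$ time. At most $2b^2/\Delta$ vertices are not light. The pairs that share
one of those are found by $O(b/\Delta)$ products of $b\times b$ Boolean matrices. Both
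steps take $\Ot(b^{(\omega+3)/2})$ time. The total is
$\Ot(mT+(m/T)^{(\omega+3)/2})$, and we choose $T=m^{(\omega+1)/(\omega+5)}$.
\end{proof}

\section{Lower Bound for Dominating Sets}

In this section we show that a smaller domination radius than that of~\cite{CGR16} forces
a set of size $\Omega(n^{1/k})$. Our graph has $N$ special vertices and $\Theta(N^k)$
vertices in all. Each vertex is close to at most $k$ special vertices.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q=R/2^k$ and $N\ge k$. For a vector $\phi$ of $N$ nonnegative integers, let
$\phi_{(j)}$ denote its $j$-th largest entry. The vertices of the graph are the vectors
$\phi$ such that
\[
\phi_{(j)}\le2^{1-j}R-q\qquad\text{whenever }\phi_{(j)}>0 .
\]
The right-hand side is $0$ for $j=k+1$, so a vertex has at most $k$ nonzero entries. Two
distinct vertices are adjacent if they differ by at most $1$ in every coordinate and the
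union of their supports has size at most $k$. Every $0/1$ vector with $k$ ones is a
vertex. As $k$ and $R$ are fixed, we get $n=\Theta(N^k)$ and $m=O(N^k)$.

We first prove that $D\le R$. Take vertices $\phi$ and $\psi$. Let $a,b\ge1$ be such that
$\phi_{(a)}$ and $\psi_{(b)}$ are positive. Using $y+z-1\le yz$ for $y,z\le1$, we obtain
\begin{equation}\label{eq:merge}
\phi_{(a)}+\psi_{(b)}-R\;\le\;(2^{1-a}+2^{1-b}-1)R-2q\;\le\;2\,(2^{1-a-b}R-q).
\end{equation}
For $0\le i\le R$ define, coordinate by coordinate,
\[
\chi^i=\max\{\phi-i,\;\psi-(R-i),\;0\}.
\]
Then $\chi^0=\phi$ and $\chi^R=\psi$. We check that this sequence gives a walk.
\begin{itemize}
\item \emph{Each $\chi^i$ is a vertex.} Let $c=\chi^i_{(j)}>0$, and consider $j$
coordinates where $\chi^i\ge c$. Say that $\phi-i\ge c$ in exactly $a$ of them. In the
other $b=j-a$ we have $\psi-(R-i)\ge c$. If $a=0$ or $b=0$, the bound on $c$ follows from
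the one for $\psi$ or $\phi$. Otherwise $2c\le\phi_{(a)}+\psi_{(b)}-R$, and
\eqref{eq:merge} gives $c\le2^{1-j}R-q$.
\item \emph{For $i<R$, the vertices $\chi^i$ and $\chi^{i+1}$ are equal or adjacent.}
They differ by at most $1$ in each coordinate. Every coordinate in the union of their
supports has $\phi\ge i+1$ or $\psi\ge R-i$. Suppose that there are $k+1$ such
coordinates, and split them into $a$ of the first kind and $b$ of the second. Then
$a,b\ge1$, since $\phi$ and $\psi$ each have at most $k$ nonzero entries. The left-hand
side of \eqref{eq:merge} is now at least $1$, and its right-hand side is $0$. This is a
contradiction.
\end{itemize}

For $1\le\ell\le N$, let $w_\ell$ be the vertex whose only nonzero entry is $R-q$, in
coordinate $\ell$. An edge changes each coordinate by at most $1$. So every vertex whose
$\ell$-th entry is zero is at distance at least $R-q=(1-2^{-k})R$ from $w_\ell$. This
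gives the lower bound on $D$. It also shows that a vertex is at distance less than $R-q$
from at most $k$ of the vertices $w_\ell$. A set as in the theorem therefore has at least
$N/k=\Omega(n^{1/k})$ vertices.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ADLV23}
A.~Abboud, M.~Dalirrooyfard, R.~Li, and V.~Vassilevska Williams.
On diameter approximation in directed graphs.
In \emph{ESA}, 2023. arXiv:2307.07583.

\bibitem{ACIM99}
D.~Aingworth, C.~Chekuri, P.~Indyk, and R.~Motwani.
Fast estimation of diameter and shortest paths (without matrix multiplication).
\emph{SIAM J. Comput.}, 28(4):1167--1181, 1999.

\bibitem{ADVXXZ25}
J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou.
More asymmetry yields faster matrix multiplication.
In \emph{SODA}, 2025.

\bibitem{BRSVW18}
A.~Backurs, L.~Roditty, G.~Segal, V.~Vassilevska Williams, and N.~Wein.
Towards tight approximation bounds for graph diameter and eccentricities.
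In \emph{STOC}, pages 267--280, 2018.

\bibitem{Bonnet21}
\'E.~Bonnet.
4 vs 7 sparse undirected unweighted diameter is SETH-hard at time $n^{4/3}$.
In \emph{ICALP}, 2021.

\bibitem{CGR16}
M.~Cairo, R.~Grossi, and R.~Rizzi.
New bounds for approximating extremal distances in undirected graphs.
In \emph{SODA}, pages 363--376, 2016.

\bibitem{CLRSTV14}
S.~Chechik, D.~H.~Larkin, L.~Roditty, G.~Schoenebeck, R.~E.~Tarjan, and
V.~Vassilevska Williams.
Better approximation algorithms for the graph diameter.
In \emph{SODA}, pages 1041--1052, 2014.

\bibitem{CG18}
K.~Choudhary and O.~Gold.
Diameter spanners, eccentricity spanners, and approximating extremal distances.
arXiv:1812.01602, 2018.

\bibitem{Cohen97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and reachability.
\emph{J. Comput. Syst. Sci.}, 55(3):441--453, 1997.

\bibitem{DLV21}
M.~Dalirrooyfard, R.~Li, and V.~Vassilevska Williams.
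Hardness of approximate diameter: Now for undirected graphs.
In \emph{FOCS}, 2021. arXiv:2106.06026.

\bibitem{EP04}
M.~Elkin and D.~Peleg.
$(1+\epsilon,\beta)$-spanner constructions for general graphs.
\emph{SIAM J. Comput.}, 33(3):608--631, 2004.

\bibitem{Fischer26}
N.~Fischer.
The Hyperclique Hypothesis is false.
arXiv:2611.03880, 2026.

\bibitem{KRQV26}
Y.~Kirkpatrick, L.~Roditty, R.~Qi, and V.~Vassilevska Williams.
New diameter approximations via distance oracle techniques.
arXiv:2604.27142, 2026.

\bibitem{Li21}
R.~Li.
Settling SETH vs.\ approximate sparse directed unweighted diameter (up to (NU)NSETH).
In \emph{STOC}, 2021. arXiv:2008.05106.

\bibitem{OpenAI26}
OpenAI.
An upper bound of $9/4$ for the matrix multiplication exponent.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RV13}
L.~Roditty and V.~Vassilevska Williams.
Fast approximation algorithms for the diameter and radius of sparse graphs.
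In \emph{STOC}, pages 515--524, 2013.

\bibitem{TZ01}
M.~Thorup and U.~Zwick.
Compact routing schemes.
In \emph{SPAA}, pages 1--10, 2001.

\bibitem{YZ05}
R.~Yuster and U.~Zwick.
Fast sparse matrix multiplication.
\emph{ACM Trans. Algorithms}, 1(1):2--13, 2005.

\end{thebibliography}
\end{document}
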